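# Liouville, classification and Obata theorems for the fractional Laplacian on convex domains and under Ricci lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all nonnegative solutions of $(-\Delta)^su=u^p$, for $0<s\le1$ and $1<p\le\frac{n+2s}{n-2s}$, on every convex domain with Neumann condition and on every complete manifold with nonnegative Ricci curvature and convex boundary. A nonzero solution exists only if $p$ is critical and the space is a Euclidean convex cone. It is then a standard bubble centred at a vertex. No assumption is made on energy, decay, global boundedness or volume growth. We also prove Obata's uniqueness theorem for the conformal fractional Laplacian when $\mathrm{Ric}\ge n-1$.

## 1. Introduction

Colorado and Ortega [CO] studied the Brezis–Nirenberg problem for the spectral fractional Laplacian with mixed Dirichlet–Neumann conditions. They follow the local theory of Lions, Pacella and Tricarico [LPT], which includes a classification of the solutions of the critical Neumann problem in convex cones. Such a classification identifies the profiles through which compactness can be lost at the Neumann boundary. Its fractional counterpart has been missing. Moving planes require symmetries that a general cone lacks, and the integral identities of Obata and Gidas–Spruck are local. We prove the fractional classification in a much more general form.

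Let $n\ge2$. Call $M$ **admissible** if it is either

- the closure of a nonempty open convex subset of $\mathbb R^n$, with no regularity assumed, or
- a complete connected Riemannian $n$-manifold with $\mathrm{Ric}\ge0$ and smooth convex, possibly empty, boundary.

Let $\Delta$ be the Neumann Laplacian of $M$, and consider
$$(-\Delta)^su=u^p,\qquad u\ge0 .\tag{1}$$
As in [CO], for $0<s<1$ we read (1) through the extension of [CS, ST]. A **solution** is the trace $u=U(\cdot,0)$ of a continuous function $U\ge0$ on $M\times[0,\infty)$, of locally finite weighted energy, such that
$$\iint y^{1-2s}\,\nabla U\cdot\nabla\varphi\,dx\,dy=2sc_s\int_M u^p\varphi(\cdot,0)\,dx,\qquad c_s=-\frac{\Gamma(-s)}{4^s\Gamma(s)},$$
for all compactly supported Lipschitz $\varphi$. For $s=1$, a solution is a continuous weak solution in $H^1_{\rm loc}(M)$. Throughout, compact sets may meet the boundary and test functions need not vanish there.

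**Theorem A.** *Let $M$ be admissible, $0<s\le1$, $p>1$ and $(n-2s)p\le n+2s$. If (1) has a solution $u\not\equiv0$, then $p=\frac{n+2s}{n-2s}$, $M$ is isometric to a convex cone in $\mathbb R^n$, and*
$$u(x)=\left(\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2-s)}\right)^{\frac{n-2s}{4s}}\left(\frac{2\varepsilon}{\varepsilon^2+|x-x_0|^2}\right)^{\frac{n-2s}2}$$
*for some $\varepsilon>0$ and some vertex $x_0$. Conversely, these functions are solutions. In particular, among smooth manifolds only $\mathbb R^n$ and the half-space carry nonzero solutions.*

Let $S$ be the sharp fractional Sobolev constant of $\mathbb R^n$. On a convex cone occupying a fraction $\alpha$ of space, every nonzero solution therefore has Sobolev quotient $\alpha^{2s/n}S$. The value for $\alpha=\frac12$ is the existence threshold in [CO].

For a closed manifold put
$$\mathcal P_s=\frac{\Gamma(B+\frac12+s)}{\Gamma(B+\frac12-s)},\qquad B=\sqrt{-\Delta+\tfrac{(n-1)^2}4}.$$
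When $\mathrm{Ric}=(n-1)g$, this is the conformal fractional Laplacian associated with the Einstein cone $dt^2+\sinh^2t\,g$.

**Theorem B.** *Let $(M^n,g)$ be closed and connected, with $\mathrm{Ric}\ge(n-1)g$, and let $0<s<1$. Let $u>0$ be a smooth solution of*
$$\mathcal P_su=\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2-s)}\,u^{\frac{n+2s}{n-2s}}.$$
*Then either $u\equiv1$, or $M$ is the unit sphere and $u=(\sqrt{1+|\xi|^2}+\xi\cdot x)^{-\frac{n-2s}2}$ for some $\xi\in\mathbb R^{n+1}$.*

### Previous results

**Euclidean space.** Here Theorem A is due to Gidas–Spruck [GS] and Caffarelli–Gidas–Spruck [CGS] for $s=1$. For $s<1$ it is due to Chen–Li–Ou [CLO], Y. Y. Li [L] and Jin–Li–Xiong [JLX]. The half-space follows by reflection.

**Cones and manifolds, $s=1$.** Finite energy solutions in convex cones were classified in [LPT, CFR]. The energy assumption was removed in low dimensions in [CDGL]. On manifolds without boundary the subcritical theorem is in [GS]. The critical theorem was recently completed by He, Sun and Wang [HSW], after [CM, CFP] and other works. J. Li [Li] treats smooth convex boundaries under a finite energy assumption. Nonconvex cones can carry nonradial solutions [CP].

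**Cones and manifolds, $s<1$.** The nonexistence results we know concern supersolutions, and are due to Gu–Huang–Sun [GHS] and Cheng [Ch]. Under Euclidean volume growth, such results necessarily stop at $p=\frac n{n-2s}$.

**Obata's theorem.** It is known on Einstein manifolds for the conformal operators of order two [O2], four [V] and six [LW]. For order one on the round sphere, Escobar [E] gave a proof of Obata type.

To our knowledge, for every $s\in(0,1)$ both the subcritical and the critical statements of Theorem A are new, as is Theorem B, except on spaces that reduce to $\mathbb R^n$ or $S^n$ by reflections or coverings. For $s=1$, Theorem A removes the energy assumption in convex cones, and on manifolds with convex boundary, in all dimensions.

### Method

We turn $U$ into an eigenfunction $\Phi$ on a space with Ricci curvature bounded below by that of hyperbolic space. We write $\Phi=\phi(V)$, where $\phi$ is chosen so that for a bubble $V$ is the hyperbolic cosine of a distance function. There are three steps.

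1. A maximum principle gives the sharp bound $|\nabla V|^2\le V^2-1$.
2. This bound makes a first-order quantity $\zeta$, which is constant for bubbles, a subsolution of a weighted Laplacian.
3. An induction on scales shows that $\zeta$ is bounded, and then that it is constant.

Gradient comparison with a model goes back to Kröger and Bakry–Qian [BQ]. Related maximum principles on Poincaré–Einstein manifolds appear in work of Lee, Case–Chang and Wang–Zhou; see [Z], which contains a version of step 1 for $s=\frac12$. Step 3 passes through a Harnack inequality of Schoen type, as do [Zh, HSW], and uses the point selection of [PQS].

## 2. Preliminaries

An admissible $M$ is an $\mathrm{RCD}(0,n)$ space; see [H] for manifolds with boundary. We use only the following standard consequences.

**(F1)** For every $o\in M$, $\Delta\, d(\cdot,o)^2\le2n$ weakly [G1]. Volume doubling and the scale-invariant Poincaré inequality hold on $M$, and hence on $(M\times[0,\infty),y^\alpha dx\,dy)$ for $\alpha>-1$. On these spaces the Harnack inequality holds, and a nonnegative weakly superharmonic function $w$ on $B_{2r}$ satisfies $\operatorname{avg}_{B_r}w\le C\operatorname{ess\,inf}_{B_r}w$ [BB].

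**(F2)** We have $e^{t\Delta}1=1$. The heat kernel satisfies two-sided Gaussian bounds, a Gaussian gradient bound and the Li–Yau inequality [LY, J2, JLZ]. Thus, if $f\ge0$ is continuous and nonzero and $H(t)=e^{t\Delta}f$ is finite, then $H(t)\to f$ locally uniformly as $t\to0$, and
$$|\nabla H(t)|\le Ct^{-1/2}H(2t),\qquad \frac{|\nabla H|^2}H\le\partial_tH+\frac n{2t}H .$$

**(F3)** A function with locally bounded weak Neumann Laplacian is locally Lipschitz [J1]. Suppose that $w$ is smooth in the interior and that $w$ and its weak Neumann Laplacian are locally Lipschitz. Then $\nabla^2w\in L^2_{\rm loc}$, with bounds in terms of these Lipschitz norms, and $Q=|\nabla w|^2$ satisfies
$$-\int\nabla\varphi\cdot\nabla Q\ge\int\varphi\,\Delta Q\qquad(\varphi\ge0),$$
where $\Delta Q$ is computed pointwise in the interior. For smooth boundaries this is the inequality $\partial_\nu Q=-2\,\mathrm{II}(\nabla w,\nabla w)\le0$. For convex sets it is the Bochner inequality of [G2, §3.3], localized with the cutoffs of [AMS].

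**Normalization.** Define the real number $N\ge n$ by $p=\frac{N+2s}{N-2s}$. Put
$$a=\tfrac N2-s,\qquad b=\tfrac N2+s=pa,\qquad \Lambda=\Gamma(b)/\Gamma(a),\qquad \gamma=c_s\Lambda .$$
After multiplying $u$ by a constant, (1) becomes $(-\Delta)^su=f$ with $f=\Lambda u^p$. We assume $u\not\equiv0$ and, unless stated otherwise, $s<1$.

**Lemma 1.** *With $K(t,y)=t^{s-1}e^{-y^2/4t}/\Gamma(s)$,*
$$U(\cdot,y)=\int_0^\infty K(t,y)\,e^{t\Delta}f\,dt\qquad(y\ge0).\tag{2}$$

*Proof.* Let $0\le f_0\le f$ with $f_0\in C_c(M)$, and let $\delta>0$. The function $W=\int Ke^{-\delta t}e^{t\Delta}f_0\,dt$ is the extension of $(\delta-\Delta)^{-s}f_0$ for the operator $\delta-\Delta$ [ST]. It lies in $H^1(y^{1-2s})$. Hence $(W-U)_+$ is a square-integrable subsolution with zero flux, and it vanishes by Caccioppoli's inequality.

Let $f_0\uparrow f$ and $\delta\downarrow0$. The right side $\tilde U$ of (2) is then at most $U$. By local energy bounds, it is a weak solution with the same flux as $U$. By Harnack's inequality, $U-\tilde U$ is a nonnegative constant. If this constant were positive, $f$ would be bounded below and $\tilde U$ would be infinite. So $U=\tilde U$ almost everywhere. Both are continuous for $y>0$, by (F2), and the case $y=0$ follows by monotone convergence. ∎

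In particular $0<U\le u$. By (2) and (F2), all derivatives $\partial_y^jU$ are locally Lipschitz on $M\times(0,\infty)$ and satisfy the Neumann condition. Since $\Delta_xU=-U_{yy}-\frac{1-2s}yU_y$, (F3) applies to $U(\cdot,y)$. The chain rule then gives the following.

**Boundary principle.** For a smooth function of $(y,U,U_y)$, the second-order identities computed below in the interior hold weakly up to $\partial M\times(0,\infty)$. For a smooth function of $(y,U,U_y,|\nabla_xU|^2)$ that is nondecreasing in the last variable, interior lower bounds for its Laplacian hold weakly.

## 3. The model function

Let $\phi$ be the solution on $[1,\infty)$ of
$$(V^2-1)\phi''+(N+1)V\phi'+ab\,\phi=0\tag{3}$$
that is regular at $1$ and satisfies $V^a\phi\to1$ at infinity. It is a multiple of ${}_2F_1(a,b;\frac{N+1}2;\frac{1-V}2)$. Euler's integral and a quadratic transformation [D] give
$$\phi=C\int_1^\infty\frac{(\tau^2-1)^{s-1/2}}{(V+\tau)^{b}}\,d\tau=C'V^{-a}\,{}_2F_1\!\left(\tfrac a2,\tfrac{a+1}2;\tfrac{N+1}2;1-V^{-2}\right).\tag{4}$$
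Gauss's connection formula gives
$$\phi=V^{-a}\big(1+O(V^{-2})\big)-\gamma V^{-b}\big(1+O(V^{-2})\big).\tag{5}$$
The error terms are convergent power series in $V^{-2}$, so (5) may be differentiated. Define the positive functions
$$\theta=-V\phi'/\phi,\qquad\chi=-\phi',\qquad h=-\chi'/\chi,\qquad k=Vh .$$

**Lemma 2.** *On $[1,\infty)$, $\theta$ increases to $a$ and $k$ increases to $a+1$. Moreover $a+1-k=O(V^{-2s})$, $\chi\asymp V^{-a-1}$, and $-h'\ge cV^{-2}$ with $c>0$.*

*Proof.* By (3) and (4), $(N+1)\theta-ab=(V^2-1)\phi''/\phi>0$ for $V>1$. Hence $\theta(V)>\theta(1)$. Also
$$V\theta'=\theta+\theta^2-\frac{(N+1)\theta-ab}{1-V^{-2}} .$$
Differentiating shows that $\theta''>0$ at any critical point $V_0>1$. Since $\theta(V_0)>\theta(1)$, such a point would force a local maximum in $(1,V_0)$, which is impossible. So $\theta'>0$ on $(1,\infty)$.

Differentiating (3) shows that $\chi/a$ is the model function with $N$ replaced by $N+2$. Thus $k$ is increasing too. The asymptotic statements follow from (5).

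Finally, Cauchy–Schwarz in (4) gives $\chi\chi''\ge\frac{b+2}{b+1}\chi'^2$. Hence $-h'\ge h^2/(b+1)\ge k(1)^2V^{-2}/(b+1)$. ∎

For $r\ge0$ put
$$q(r)=-\frac d{dr}\log\phi(\cosh r)=\theta(\cosh r)\tanh r,\qquad\sigma=q'>0 .$$
Then $q$ maps $[0,\infty)$ onto $[0,a)$. Writing $\theta=q\coth r$, we obtain from (3) and (5)
$$\sigma+N\theta=ab+q^2,\qquad\sigma'=2q\sigma-N\sigma\coth r+\frac{Nq}{\sinh^2r},\tag{6}$$
$$a^2-q^2\sim4as\gamma\,\phi(\cosh r)^{p-1}\qquad(r\to\infty).\tag{7}$$

**Lemma 3.** *Let $j=\sigma\sinh r/q$. Then $\lambda=j'/j$ lies between $0$ and $1-2s$.*

*Proof.* The function $j$ is smooth and even, so $\lambda(0)=0$. By (5), $\sigma'/\sigma\to-2s$, so $\lambda\to1-2s$ at infinity. It suffices to exclude a positive local maximum and a negative local minimum.

Put $S_\pm=ab/q\pm q$, so that $0<S_-<S_+$. From (6),
$$S_+\sinh r=j+N\cosh r,\qquad S_\pm'=-\frac{jS_\mp}{\sinh r}.$$
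Differentiating the first identity gives $\lambda=\coth r+\frac N{j\sinh r}-S_-$. Differentiating again gives
$$j\sinh r\;\lambda'=(j^2-1)S_+-N\lambda .$$
At a critical point of $\lambda$ we thus have $j^2-1=N\lambda/S_+$, and one more differentiation yields
$$\sinh^2r\;\lambda''=\lambda\left[2j(j+N\cosh r)-N\,S_-/S_+\right].$$
Since $\theta=q/\tanh r$ is increasing, $j\cosh r\ge1$. So the bracket is positive, and $\lambda''$ has the sign of $\lambda$. ∎

## 4. Two differential inequalities

We use two metrics on $X=M\times(0,\infty)$.

- **(I)** $M$ is admissible, $g_+=y^{-2}(g+dy^2)$ and $\psi=1/y$.
- **(II)** $M$ is as in Theorem B, $g_+=dt^2+\sinh^2t\,g$, $\psi=\cosh t$ and $N=n$.

In this section all derivatives and norms refer to $g_+$. In both cases $\nabla^2\psi=\psi g_+$ and $|\nabla\psi|\le\psi$, with equality in (I). The tensor $\mathrm{Ric}_{g_+}+ng_+$ is nonnegative and annihilates $\nabla\psi$. Put
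$$\mathcal L=\Delta_{g_+}+(N-n)\langle\nabla\log\psi,\nabla\,\cdot\,\rangle .$$
In case (I), $\mathcal L=y^2(\Delta_x+\partial_y^2)-(N-1)y\partial_y$.

Let $\Phi>0$ solve $\mathcal L\Phi+ab\,\Phi=0$. Put $\ell=\log\Phi$ and $z=|\nabla\ell|^2$. Where $z<a^2$, define $r$ by $q(r)^2=z$, and set
$$T=\log\frac{\Phi}{\phi(\cosh r)}=\ell+F(z).$$
Here $F$ is smooth on $[0,a^2)$, with $F'=\frac1{2\sigma}$ and $F''=-\frac{\sigma'}{4q\sigma^3}$.

**Lemma 4.** *There is a constant $0<\beta<N$ such that $W=1-e^{-sT/a}$ satisfies $\mathcal LW+\beta|\nabla W|\ge0$.*

*Proof.* We have $\mathcal L\ell=-ab-z=-\sigma-N\theta$. Bochner's formula gives
$$\tfrac12\mathcal Lz\ge\mathcal H-\langle\nabla\ell,\nabla z\rangle-Nz,\qquad \mathcal H=|\nabla^2\ell|^2+(N-n)\langle\nabla\log\psi,\nabla\ell\rangle^2 .$$
Where $z=0$, we have $\nabla T=0$, $\mathcal H\ge\frac{(ab)^2}{N+1}$ and $\sigma=\frac{ab}{N+1}$. Hence $\mathcal LT\ge0$ there.

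Elsewhere let $e=\nabla\ell/q$ and $T_e=\langle\nabla T,e\rangle$. Then
$$\nabla z=2\sigma(\nabla T-\nabla\ell),\qquad\nabla^2\ell(e,\cdot)=\frac\sigma q(\nabla T-\nabla\ell).$$
By Cauchy–Schwarz,
$$\mathcal H\ge|\nabla^2\ell(e,\cdot)|^2+\frac{\big(\mathcal L\ell-\nabla^2\ell(e,e)\big)^2}N\ge\frac{\sigma^2}{q^2}|\nabla T-\nabla\ell|^2+N\theta^2+\frac{2\theta\sigma}qT_e .$$
Insert this into $\mathcal LT=\mathcal L\ell+F'\mathcal Lz+F''|\nabla z|^2$, and use $\sigma/q-\sigma'/\sigma=\coth r-\lambda$. The result is
$$\mathcal LT\ge-\sigma-N\theta+\frac{\coth r-\lambda}q|\nabla T-\nabla\ell|^2+\frac{N(\theta^2-q^2)}\sigma+2T_e\coth r-2q(T_e-q).$$
The terms not involving $\nabla T$ sum to
$$2q^2-N\theta+\frac{Nq^2}{\sigma\sinh^2r}-\frac{q\sigma'}\sigma,$$
which vanishes by (6). Therefore
$$\mathcal LT\ge\frac{\coth r-\lambda}q|\nabla T|^2+2(\lambda-q)T_e .$$
By Lemma 3, the first coefficient is at least $\min(1,2s)/a\ge s/a$. Also
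$$2|\lambda-q|\le\beta:=2\max\{a+(2s-1)_+,\,1-2s\}.$$
We have $\beta<N$ because $0<s<1$ and $N\ge2$. The inequality for $W$ follows. ∎

Suppose $T\le0$. Then $\Phi=\phi(V)$ with $V\ge\cosh r$, so $|\nabla\ell|\le q(\operatorname{arcosh}V)$. That is,
$$\Phi=\phi(V),\qquad V\ge1,\qquad P:=V^2-1-|\nabla V|^2\ge0 .\tag{8}$$

**Lemma 5.** *Assume (8), and put $\zeta=V\psi-\langle\nabla V,\nabla\psi\rangle$. Then $\zeta>0$ and*
$$\mathcal LV=(N+1)V-hP,\tag{9}$$
$$\mathcal L\zeta-2h\langle\nabla V,\nabla\zeta\rangle=P\,(k'\psi-h'\zeta)\ge c\,P\zeta/V^2 .\tag{10}$$

*Proof.* Positivity follows from $|\nabla V|<V$, and (9) follows from (3).

Let $J=\langle\nabla V,\nabla\psi\rangle$. We have $\mathcal L\psi=(N+1)\psi$, and the polarized Bochner formula gives
$$\mathcal LJ=\langle\nabla\mathcal LV,\nabla\psi\rangle+2\psi\mathcal LV+(1-N)J .$$
With (9), this yields $\mathcal L\zeta=\psi hP+\langle\nabla(hP),\nabla\psi\rangle$.

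Put $E=\nabla^2V-Vg_+$. Then $\nabla P=-2E\nabla V$ and $\nabla\zeta=-E\nabla\psi$, so $\langle\nabla P,\nabla\psi\rangle=2\langle\nabla V,\nabla\zeta\rangle$. Since $J=V\psi-\zeta$ and $k'=h+Vh'$, the identity in (10) follows. The inequality follows from Lemma 2. ∎

## 5. The sharp gradient estimate

In case (I), the extension equation says that $\Phi=y^aU$ solves $\mathcal L\Phi+ab\,\Phi=0$.

**Proposition 6.** *The function $\Phi=y^aU$ satisfies (8).*

*Proof.* **Step 1: regularization.** Fix $0<\vartheta<1$ and $\varepsilon>0$. Let
$$A=\int_1^\infty e^{1-\tau}e^{\varepsilon\tau\Delta}\,d\tau,\qquad\hat f=\vartheta Af,\qquad\hat u=\vartheta Au,\qquad\hat U=\vartheta AU .$$
The convolution of $t^{s-1}$ with the probability density of $\varepsilon\tau$ is at most $Ct^{s-1}$, with $C$ independent of $\varepsilon$. Hence $\hat U\le\hat u\le Cu$, and (2) holds for the pair $\hat U,\hat f$. By dominated convergence and interior elliptic estimates, $\hat U\to U$ in $C^1_{\rm loc}$ of the interior as $\varepsilon\to0$ and $\vartheta\to1$.

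It therefore suffices to prove $T\le0$ for $y^a\hat U$. We drop the hats. By Jensen's inequality we now have
$$f\ge\vartheta^{1-p}\Lambda u^p\ge\vartheta^{1-p}\Lambda U^p .\tag{11}$$
By (F2) and the form of $A$, the function $H=e^{t\Delta}f$ satisfies
$$\frac{|\nabla H|^2}H\le\partial_tH+\frac N{2(t+\varepsilon)}H,\qquad\partial_tH\le\frac H\varepsilon .$$
So $|\nabla H|/H$ and $|\partial_tH|/H$ are globally bounded. Moreover $G=\partial_tH+\frac N{2t}H$ is positive, and $|\nabla H|^2\le HG$.

**Step 2: behaviour near $y=0$.** Choose $\eta\in(0,1)$ with $(1-\eta)^2>\vartheta^{p-1}$. There is $t_0>0$ such that on $M\times(0,t_0]$,
$$|\nabla H|^2\le\eta HG,\qquad(1-\eta)f\le H\le2f .$$
Put
$$I=-\frac{yU_y}U=\frac1U\int_0^\infty\frac{y^2}{2t}KH\,dt,$$
and let $I_0$ be the part of this integral over $(0,t_0)$. Integration by parts gives
$$0<\int_0^\infty tKG\,dt=U\,(a-I/2).$$
The boundary term at infinity vanishes along a sequence, because $\int t^{s-1}H\,dt<\infty$. Cauchy–Schwarz in (2) now gives
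$$\frac{y^2|\nabla_xU|^2}{U^2}\le\big(I-(1-\eta)I_0\big)(2a-I).$$
Since $z=y^2|\nabla_xU|^2/U^2+(a-I)^2$, we obtain
$$0<(1-\eta)I_0(2a-I)\le a^2-z\le2aI .\tag{12}$$
Thus $z<a^2$ locally uniformly, and $T$ is defined and locally bounded.

As $y\to0$ we have $\int_0^{t_0}\frac{y^2}{2t}K\,dt\sim2sc_sy^{2s}$. Hence, uniformly in $x$,
$$I\le I_0+\frac{y^2}{2t_0}\le Cy^{2s}.$$
By (11), also uniformly in $x$,
$$I_0\ge(1-\eta)\vartheta^{1-p}\big(2s\gamma-o(1)\big)\Phi^{p-1}.$$
By (12), $r\to\infty$ uniformly. Comparing (12) with (7) gives
$$e^{(p-1)T}\le(1+o(1))\,\vartheta^{p-1}(1-\eta)^{-2}.$$
So there is $y_0>0$ such that $T\le0$ on $M\times(0,2y_0]$.

**Step 3: the maximum principle.** By the boundary principle, Lemma 4 holds weakly. Note that $W\le1$, and that
$$\mathcal L\log y+\beta|\nabla\log y|_{g_+}=\beta-N<0 .$$
Given $\kappa>0$, define $y_1$ by $\kappa\log(y_1/y_0)=2$. Put
$$w=W-\kappa\log(y/y_0)-\kappa'\sqrt{1+d(x,o)^2}.$$
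For all small $\kappa'>0$, (F1) gives $\mathcal Lw+\beta|\nabla w|_{g_+}\ge c>0$ weakly on $M\times(y_0,y_1)$. Also $w_+$ has compact support in this slab.

Suppose $\operatorname{ess\,sup}w>0$ there. Test with $v=(w-l)_+$, where $0<l<\operatorname{ess\,sup}w$. With the norm of $g_+$ and the measure $y^{-N-1}dx\,dy$,
$$\int|\nabla v|^2+c\int v\le\beta\int v|\nabla v|\le\int|\nabla v|^2+\frac{\beta^2}4\int v^2 .$$
This is impossible when $\operatorname{ess\,sup}w-l<4c/\beta^2$. So $w\le0$. Letting $\kappa'\to0$ and then $\kappa\to0$ gives $T\le0$. ∎

## 6. A Liouville theorem without growth conditions

In this section $(Y,\mu)$ is one of the following:

- $M\times[0,\infty)$, with the product metric, $d\mu=y^{3-2s}dx\,dy$ and $D=N+4-2s$;
- for $s=1$, an unbounded admissible $M$, with its volume measure and $D=N$.

Let $\mathcal D=\operatorname{div}_\mu\nabla$. In both cases $D>2$. By (F1), $\mathcal Dd^2\le2D$ weakly, where $d$ is the distance from any point.

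**Proposition 7.** *Let $\rho,\omega,\zeta$ be positive, locally bounded functions in $H^1_{\rm loc}(Y,\mu)$. Assume that $\rho$ and $\omega$ are continuous on $Y$, and that $\zeta$ is continuous in the interior. Suppose that, weakly and with fixed positive constants,*
$$P:=2\rho\zeta-|\nabla\rho|^2-1\ge0,\qquad\mathcal D\rho\ge D\zeta-CP/\rho,\tag{13}$$
$$\omega\asymp\rho^{-(D-2)/2},\qquad\mathcal D\omega\le-c\,\omega P/\rho^2,\tag{14}$$
$$\omega^{-2}\operatorname{div}_\mu(\omega^2\nabla\zeta)\ge c\,\zeta P/\rho^2 .\tag{15}$$
*Then $\zeta$ is constant and $P\equiv0$.*

*Proof.* **Step 1: a local growth estimate.** We show that there are $\varepsilon,c_0>0$ such that, for every interior point $\xi_0$ and all $m,R>0$,
$$\zeta\le m\text{ on }B_R(\xi_0),\quad\zeta(\xi_0)\ge(1-\varepsilon)m\quad\Longrightarrow\quad\sup_{B_R(\xi_0)}\rho\ge c_0mR^2 .\tag{16}$$

Centre all balls at $\xi_0$, and let $d=d(\cdot,\xi_0)$. Put $\varrho=\sqrt{2\rho/m}$ and $l=\varrho(\xi_0)$. By (13), $|\nabla\varrho|\le1$ on $B_R$, so $\varrho\le d+l$ there.

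Let $L\ge8$ be a constant to be chosen. Call $r\in[Ll,R]$ *good* if $B_r$ contains an interior point at which
$$\zeta\ge(1-2\varepsilon)m\qquad\text{and}\qquad\varrho\ge r/L .$$
If $Ll>R/8$, then (16) is immediate. Otherwise $r=Ll$ is good. It suffices to prove that if $r\le R/8$ is good, then so is $2r$.

By (14) and (15), the function $w=\omega(1-\zeta/m)\ge0$ satisfies
$$\mathcal Dw\le-c\,\omega P/\rho^2\quad\text{on }B_R .\tag{17}$$
Put $\omega_r=(mr^2)^{-(D-2)/2}$. On $B_{4r}$ we have $\rho\le Cmr^2$ and $\omega\ge c\,\omega_r$. At the point provided by goodness, $w\le C_L\varepsilon\omega_r$. The weak Harnack inequality gives
$$\operatorname{avg}_{B_{4r}}w\le C_L\varepsilon\omega_r .$$
Test (17) with $\varphi=(16r^2-d^2)_+^2$, which satisfies $\mathcal D\varphi\ge-Cr^2\mathbf 1_{B_{4r}}$. This gives $r^2\operatorname{avg}_{B_{2r}}(\omega P/\rho^2)\le C\operatorname{avg}_{B_{4r}}w$. Together these bounds imply
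$$\operatorname{avg}_{B_{2r}}\Big(1-\frac\zeta m+\frac P{m\rho}\Big)\le C_L\varepsilon .$$

By (13),
$$\mathcal D\,\frac{d^2-\varrho^2}2\le C\Big(1-\frac\zeta m+\frac P{m\rho}\Big).$$
Test this with $(2r-d)_+$. The left side becomes $\int_{B_{2r}}(d-\varrho\,\nabla\varrho\cdot\nabla d)\,d\mu$, which is at least $\int_{B_{2r}}(d-\varrho)\,d\mu$. Hence
$$\operatorname{avg}_{B_{2r}}(d+l-\varrho)\le(C_L\varepsilon+1/L)\,r .$$
The integrand is nonnegative and $2$-Lipschitz on $B_{2r}$. Choose $L$ large and then $\varepsilon$ small. By doubling, the integrand is then at most $r/4$ on $B_r$. Thus $\varrho\ge r/4\ge2r/L$ on the shell $B_r\setminus B_{r/2}$.

By (15) and the maximum principle, the supremum of $\zeta$ on this shell is at least $\zeta(\xi_0)$. So $2r$ is good, and (16) follows.

**Step 2: $\zeta$ is bounded.** Fix $o\in Y$. The function $\omega$ is superharmonic, and $d(\cdot,o)^{2-D}$ is subharmonic away from $o$. Comparison gives $\omega\ge c(1+d(\cdot,o))^{2-D}$, so
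$$\rho\le C(1+d(\cdot,o))^2 .$$
Let $\xi_1$ be an interior point and put $R_1=1+d(\xi_1,o)$. Then $\rho\le C_1R_1^2$ on $B_{R_1}(\xi_1)$, with $C_1$ independent of $\xi_1$. Fix $C_2$ with $c_0C_2^2>C_1$.

Given $\xi_i$, put $r_i=C_2R_1\zeta(\xi_i)^{-1/2}$. If $B_{r_i}(\xi_i)\subset B_{R_1}(\xi_1)$, then (16) forces the existence of an interior point $\xi_{i+1}\in B_{r_i}(\xi_i)$ with
$$\zeta(\xi_{i+1})>\zeta(\xi_i)/(1-\varepsilon).$$
The radii satisfy $\sum r_i\le CR_1\zeta(\xi_1)^{-1/2}$. If $\zeta(\xi_1)$ exceeds a fixed constant, this sum is less than $R_1$ and the construction never stops. That contradicts local boundedness. So $m=\sup\zeta<\infty$.

**Step 3: $\zeta$ is constant.** Choose $\xi_0$ with $\zeta(\xi_0)\ge(1-\varepsilon)m$. By (16) and (14), $\inf_{B_R}\omega\le CR^{2-D}$ for all $R$. By (13), $\rho\ge1/(2m)$, so $\omega$ is bounded. The weak Harnack inequality now gives, for $R\ge1$,
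$$\int_{B_R}\omega^2d\mu\le C\int_{B_R}\omega\,d\mu\le CR^{2-D}\mu(B_R)\le CR^2 .$$
Hence the logarithmic cutoffs $\eta_R$ between $B_R$ and $B_{R^2}$ satisfy $\int\omega^2|\nabla\eta_R|^2d\mu\to0$. Testing (15) with $\eta_R^2\zeta$ gives
$$\int\omega^2\eta_R^2|\nabla\zeta|^2d\mu\le4m^2\int\omega^2|\nabla\eta_R|^2d\mu\to0 .$$
So $\zeta$ is constant, and (15) gives $P\equiv0$. ∎

## 7. Proof of Theorem A

We first show that $v=u^{-1/a}$ satisfies the Neumann condition and
$$\Delta v=N\zeta,\qquad1+|\nabla v|^2=2\zeta v\qquad\text{for a constant }\zeta>0 .\tag{18}$$

### The case $s<1$

Take $V$, $P$ and $\zeta$ from Proposition 6 and Lemma 5, and put
$$\rho=yV,\qquad\omega=y^{-a-1}\chi(V).$$
From now on gradients refer to the product metric, and $\mathcal D=\Delta_x+\partial_y^2+\frac{3-2s}y\partial_y$. The definitions and (9) give
$$\zeta=\frac{\rho_y}y,\qquad P=2\rho\zeta-|\nabla\rho|^2-1,\qquad\mathcal D\rho=D\zeta-\frac{kP}\rho .\tag{19}$$
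For any function $\Psi$,
$$\mathcal D(y^{-a-1}\Psi)=y^{-a-3}\big(\mathcal L+(a+1)(b-1)\big)\Psi .$$
Apply this to $\Psi=\chi(V)$, using (9) and the derivative of (3). This gives the first identity below; the second is a rewriting of (10):
$$\mathcal D\omega=\frac\omega{y^2}\big(h'P-2(a+1-k)\big),\qquad\frac{\operatorname{div}_\mu(\omega^2\nabla\zeta)}{\omega^2}=\frac P{y^2}\Big(\frac{k'}y-h'\zeta\Big).\tag{20}$$
Since $D-2=2(a+1)$, Lemma 2 shows that (13)–(15) hold for $y>0$. We must extend them across $y=0$.

As $y\to0$, (5) gives $\rho\to v$ and $\omega\to av^{-a-1}$ locally uniformly. Put $Z=\omega\zeta$. Differentiating $U=y^{-a}\phi(V)$ gives
$$y^{2-2s}Z=-y^{1-2s}U_y-y^{-b}\big(a\phi(V)+V\phi'(V)\big).$$
By (2) and (F2), $-y^{1-2s}U_y\to2sc_sf=2s\gamma u^p$. By (5), $y^{-b}(a\phi+V\phi')\to2s\gamma v^{-b}=2s\gamma u^p$. The two limits cancel, so
$$Z=o(y^{2s-2})\quad\text{locally uniformly as }y\to0 .$$
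By (20) and Lemma 2, we also have locally
$$\mathcal DZ\ge-2(a+1-k)y^{-2}Z\ge-C_0y^{2s-2}Z .$$

Fix $0<\alpha<\min(2s,2-2s)$, and put $\eta_0=1-y^\alpha$ and $\eta_1=y^{2s-2}(1+y^\alpha)$. Since $\mathcal Dy^\nu=\nu(\nu+2-2s)y^{\nu-2}$, there is a small $y_1>0$ such that on $(0,y_1]$
$$(\mathcal D+C_0y^{2s-2})\eta_1\le0,\qquad(\mathcal D+C_0y^{2s-2})\eta_0\le-2n\eta_1 .$$
By (F1), the function
$$\mathcal B=C\big(d(x,x_1)^2\eta_1+\eta_0\big)+\delta\eta_1$$
is therefore a positive supersolution of $\mathcal D+C_0y^{2s-2}$ on $B_1(x_1)\times(0,y_1)$. For $C$ large and independent of $\delta>0$, it dominates $Z$ on $\{d(x,x_1)=1\}$, on $\{y=y_1\}$, and near $y=0$. The maximum principle for $Z/\mathcal B$ gives $Z\le\mathcal B$. Letting $\delta\to0$, we get $Z(x_1,y)\le C$, locally uniformly in $x_1$.

Thus $\zeta$ is locally bounded on $Y$. By (19), so are $P$ and $|\nabla\rho|$.

The set $\{y=0\}$ has zero $\mu$-capacity, since a cutoff at height $\delta$ has local energy $O(\delta^{2-2s})$. Caccioppoli's inequality with these cutoffs shows that $\omega,\zeta\in H^1_{\rm loc}(Y,\mu)$. The same cutoffs show that (13)–(15) hold weakly on all of $Y$.

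By Proposition 7, $\zeta$ is constant and $P=0$. Then $\rho=v+\zeta y^2/2$, and (19) gives (18).

### The case $s=1$

If $M$ is compact, integrating the equation gives $u\equiv0$. Otherwise $u$ is positive by (F1), and (F3) applies to it. Here $\Lambda=a(a+1)$. With $\zeta=(1+|\nabla v|^2)/(2v)$, the equation reads $\Delta v=N\zeta$. Bochner's formula gives, in the interior,
$$u^{-2}\operatorname{div}(u^2\nabla\zeta)=v^{-1}\Big(|\nabla^2v|^2-\tfrac1N(\Delta v)^2+\mathrm{Ric}(\nabla v,\nabla v)\Big)\ge0 .$$
By (F3) the inequality holds weakly on $M$. Proposition 7, with $\rho=v$, $\omega=u$ and $P=0$, gives (18).

### Conclusion

Apply $\frac12\Delta$ to the second equation in (18). This gives
$$N\zeta^2=|\nabla^2v|^2+\mathrm{Ric}(\nabla v,\nabla v)\ge N^2\zeta^2/n .$$
Since $N\ge n$, we conclude that $N=n$ and $\nabla^2v=\zeta g$. In particular $p$ is critical.

If $M$ is a convex set, then
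$$v=\frac\zeta2|x-x_0|^2+\frac1{2\zeta}$$
for some $x_0\in\mathbb R^n$. The Neumann condition says that $(x-x_0)\cdot\nabla\mathbf 1_M=0$ in distributions. So $M$ is a cone with vertex $x_0$, and $u$ has the stated form with $\varepsilon=1/\zeta$.

If $M$ is a manifold, then $\nabla v$ is tangent to the boundary and grows at most linearly. Its flow is therefore complete, and it consists of homotheties. A contracting homothety has a fixed point $x_0$. Hence $M$ is isometric to its tangent cone at $x_0$, which is $\mathbb R^n$ or a half-space, and the previous case applies.

Conversely, a bubble solves (1) on $\mathbb R^n$, and both it and its extension are radial in $x-x_0$. They therefore satisfy the Neumann condition on every convex cone with vertex $x_0$. ∎

## 8. Proof of Theorem B

We work in case (II) and put $y=1/\psi$.

**The extension.** Write $u=\sum u_i$, where $-\Delta u_i=\alpha_i(\alpha_i+n-1)u_i$ and $\alpha_i\ge0$. By Lichnerowicz's theorem, each $\alpha_i$ is either $0$ or at least $1$. Let $\phi_i$ be the model function with $N$ replaced by $n+2\alpha_i$. Then
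$$\Phi=\sum_iu_i(x)\,(\sinh t)^{\alpha_i}\,\phi_i(\cosh t)$$
solves $\mathcal L\Phi+ab\,\Phi=0$.

By Lemma 2, $0<\psi^{a+\alpha_i}\phi_i(\psi)\le1$ and $|\psi\phi_i'|\le(a+\alpha_i)\phi_i$. Since $u$ is smooth, $\Phi$ and $|\nabla\Phi|_{g_+}$ are bounded near $t=0$. For the same reason, $U=\psi^a\Phi$ tends to $u$ in $C^\infty(M)$ as $y\to0$. In terms of $U$, the equation is
$$\partial_y\Big(y^{1-2s}(1-y^2)^{\frac{n+1}2}U_y\Big)=y^{1-2s}(1-y^2)^{\frac{n-1}2}\Big(a(a+1)U-\frac{\Delta_gU}{1-y^2}\Big).$$
The right side is $O(y^{1-2s})$. We integrate, and identify $\lim y^{1-2s}U_y$ on each eigenspace by (5). This gives
$$yU_y=-2sc_sy^{2s}\mathcal P_su+O(y^2),\qquad U=u-c_sy^{2s}\mathcal P_su+O(y^2).\tag{21}$$

**The gradient estimate.** For $\tau\in[0,1]$ put $u_\tau=1-\tau+\tau u$. Its extension is $\Phi_\tau=(1-\tau)\phi(\psi)+\tau\Phi$. By convexity, $\mathcal P_su_\tau\ge\Lambda u_\tau^p$. By (21) and (7), uniformly in $x$ and $\tau$ as $y\to0$,
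$$a^2-z_\tau\sim4asc_s\,y^{2s}\,\frac{\mathcal P_su_\tau}{u_\tau},\qquad e^{(p-1)T_\tau}\to\frac{\Lambda u_\tau^p}{\mathcal P_su_\tau}\le1 .$$
In particular, there is $t_1$ such that $|\nabla\Phi_\tau|<a\Phi_\tau$ for $t\ge t_1$ and all $\tau$.

Let $\mathcal I$ be the set of $\tau$ for which $\inf_{t\le t_1}(a\Phi_\tau-|\nabla\Phi_\tau|)>0$. It is open in $[0,1]$ and contains $0$.

Let $\tau\in\mathcal I$, so that Lemma 4 applies to $\Phi_\tau$ on all of $X$. Fix $\beta<\beta'<n$ and put
$$\mathcal B(t)=\int_t^\infty e^{\beta' t'}(\sinh t')^{-n}\,dt' .$$
This function is positive, tends to $\infty$ as $t\to0$, and satisfies $\mathcal L\mathcal B+\beta|\nabla\mathcal B|<0$. For $\kappa>0$, the function $W_\tau-\kappa\mathcal B$ thus has no interior maximum. Its upper limits at both ends are nonpositive. Letting $\kappa\to0$ gives $T_\tau\le0$.

For $\tau\in\mathcal I$, the bound $|\nabla\log\Phi_\tau|\le a$ bounds $\Phi_\tau$ below on $\{t\le t_1\}$, uniformly in $\tau$. Then $T_\tau\le0$ bounds $r$ above there, which keeps $z_\tau$ uniformly below $a^2$. So $\mathcal I$ is closed. Hence $1\in\mathcal I$, and $\Phi$ satisfies (8).

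**Rigidity.** The function $\zeta$ is bounded near $t=0$. With $\rho=yV$, (5) and (21) give
$$\rho^{-a}-\gamma y^{2s}\rho^{-b}=u-\gamma y^{2s}u^p+O(y^2).$$
Hence $\rho^{-a}=u+O(y^2)$. Using (5) and (21) again,
$$\chi(V)\zeta=y^{a-1}\big(2s\gamma y^{2s}(u^p-\rho^{-b})+O(y^2)\big)=O(y^{a+1}).$$
So $\zeta$ is bounded on $X$.

By (10), $\operatorname{div}_{g_+}(\chi(V)^2\nabla\zeta)\ge0$. The measure $\chi(V)^2d\mathrm{vol}_{g_+}$ is finite, since its density is $O(e^{-(2-2s)t})$. The tip $t=0$ has zero capacity. Caccioppoli's inequality therefore shows that $\zeta$ is constant, and (10) gives $P=0$.

Now $|\nabla V|^2=V^2-1$ and $\Delta_{g_+}V=(n+1)V$. Bochner's formula gives $|\nabla^2V|^2\le(n+1)V^2$, which forces $\nabla^2V=Vg_+$. Hence
$$V=v_0\cosh t+v_1(x)\sinh t,$$
where $v_0$ is constant because $\nabla V$ is bounded at the tip. The remaining equations give
$$\nabla_g^2v_1=-v_1g,\qquad v_0^2=1+v_1^2+|\nabla_gv_1|^2,\qquad u^{-1/a}=v_0+v_1 .$$
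If $v_1\equiv0$, then $u\equiv1$. Otherwise, by [O1], $M$ is the unit sphere and $v_1=\xi\cdot x$, so that $v_0=\sqrt{1+|\xi|^2}$. ∎
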